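\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\BW}{\textup{BW}}
\newcommand{\Min}{\textup{Min}}
\newcommand{\wt}{\textup{wt}}
\newcommand{\lz}{\textup{lz}}
\newcommand{\Tr}{\textup{Tr}}
\newcommand{\cE}{{\mathcal E}}

\title{Asymptotically good strongly perfect lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\small
{\sc Abstract.}
Three series of lattices of dimension $N=2^m$ are constructed whose minimal vectors form spherical $7$-designs and whose Hermite invariant $\gamma$ far exceeds the Barnes-Wall value $\sqrt{N/2}$.
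The lattices of the first series are computable in polynomial time and have $\gamma$ of the largest possible order $N$.
Those of the second are even unimodular with $\gamma\sim N/(2\pi e)$, the asymptotic value of the Minkowski-Hlawka bound.
Those of the third are invariant under the extraspecial group and a Singer cycle and have
$$\gamma=N\cdot 2^{-\Theta(\sqrt{\log N})},$$
which is shown to be optimal for this symmetry. They are strict local minima of the Epstein zeta function for all $s\geq N/2+0.98^N$.
}

\section{Introduction}

The Barnes-Wall lattice $\BW_m$ of dimension $N=2^m$ is the classical example of a locally densest lattice in large dimension whose parameters are all known (\cite{BarnesWall}, \cite{BE}).
Its local optimality is explained by Venkov's theory \cite{Venkov}: it is \emph{strongly perfect}, and for $m\geq 3$ its layers are even spherical $7$-designs \cite{Bachoc}.
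Globally it is a poor packing. Its Hermite invariant is
$$\gamma(\BW_m)=\sqrt{N/2},$$
whereas the Hermite constant has order $N$.
A series of lattices is called \emph{asymptotically good} if $\gamma\geq cN$ for a fixed $c>0$, or equivalently if its packing density is $2^{-O(N)}$.

Hu and Nebe \cite{HuNebe} found new strongly perfect lattices close to $\BW_m$, some of them denser than $\BW_m$. They point out that the asymptotic density does not improve: $\gamma$ still has order $\sqrt N$.
Further series come from the groups in \cite{Tiep}, but we know of no published series of strongly perfect lattices for which $\gamma/\sqrt N$ is shown to be unbounded.
So one may ask whether Venkov's criterion can detect good packings in large dimension at all.

The present paper shows that it can. We construct lattices
$$\Lambda_m,\ L_m,\ \Gamma_m\ \supseteq\ \BW_m \quad\mbox{(up to scaling)}$$
that contain $\BW_m$ with index $N^{N/4-o(N)}$ and still have exactly its minimal vectors.
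The lattices $\Lambda_m$ are asymptotically good, and a basis can be computed in time polynomial in $N$ (Theorem \ref{good}).
The lattices $L_m$ are even unimodular with
$$\min(L_m)=(1-o(1))\frac{N}{2\pi e}$$
(Corollary \ref{CT}).
Asymptotically this is the bound of Conway and Thompson \cite[Chapter II, Theorem 9.5]{MH}. The resulting density $2^{-N+o(N)}$ has the same exponent as the best lower bounds for unrestricted lattices (\cite{Klartag}, \cite{GGS}).

The lattices in \cite{HuNebe} are invariant under the extraspecial group $\cE$ and a Singer cycle $\sigma$, and by \cite{Coulangeon} they are local minima of the Epstein zeta function for $s>N/2$.
The lattices $\Gamma_m$ keep this symmetry and, for large $m$, satisfy
$$N\cdot 2^{-6\sqrt m-5}\leq \gamma(\Gamma_m)\leq N\cdot 2^{-\sqrt m/3}.$$
The upper bound holds for every lattice invariant under $\cE$ and $\sigma$ (Theorems \ref{sym} and \ref{upper}). So this symmetry is compatible with $\gamma=N^{1-o(1)}$, but not with being asymptotically good.
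The $\Gamma_m$ also keep the minimality of the zeta function, outside an exponentially short interval next to the pole (Theorem \ref{zeta}).

Asymptotically good lattices were constructed in polynomial time by Litsyn and Tsfasman \cite{LT}, following the constructions from codes in \cite{BarnesSloane} and \cite{BCS}.
Such constructions bound the minimum. For local optimality one needs control of the set of minimal vectors, and a single additional pair of them destroys the design.
Our tool is Lemma \ref{key}: a small part of the parity checks of a Reed-Muller code already determines all words of weight less than $3/2$ times the minimum distance.
The lemma belongs to the method of locator polynomials, by which Augot, Charpin and Sendrier \cite{ACS} compare the minimum weight words of BCH and Reed-Muller codes.
We lift these checks to the $2$-adic integers, as in the work of Abdukhalikov \cite{Abd} on affine invariant lattices and in Construction $\textup{D}^{\textup{(cyc)}}$ of \cite{HuNebe}.

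\section{Preliminaries}

\subsection{Strongly perfect lattices}

The \emph{norm} of a vector $v$ is $(v,v)$. For a lattice $L\subset\RR^N$ we write $\min(L)$ for the least non-zero norm, $\Min(L)$ for the set of vectors of this norm, $L^{\#}$ for the dual lattice, and
$\gamma(L)=\min(L)/\det(L)^{1/N}$, where $\det(L)$ is the determinant of a Gram matrix.
The lattice $L$ is \emph{strongly perfect} if $\Min(L)$ is a spherical $4$-design.
Then $L$ is a local maximum of the density among lattices \cite{Venkov}, and even among periodic packings \cite{Sch}.

\subsection{The Barnes-Wall chain}

Let $V$ be an affine space of dimension $m\geq1$ over $\FF_2$. Its affine subspaces are called \emph{flats}, and $\chi_U\in\ZZ^V$ is the characteristic function of $U\subseteq V$. We give $\RR^V$ the standard inner product. For $k\geq 0$ put
$$B^k(V):=\langle\, 2^{\lceil (m+k-\dim U)/2\rceil}\chi_U \mid U\subseteq V \mbox{ a flat}\,\rangle_{\ZZ},\qquad \BW_m:=B^0(V).$$
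So $2B^k(V)=B^{k+2}(V)\subseteq B^{k+1}(V)\subseteq B^k(V)$. We use the following known facts.

\begin{proposition}\label{BW} (see \cite{BarnesWall}, \cite{BE}, \cite{Bachoc})
\begin{itemize}
\item[(a)] Fix an origin and a basis of $V$. The generators for which $U$ is spanned by a subset of this basis form a $\ZZ$-basis of $B^k(V)$. In particular $|B^0(V)/B^1(V)|=2^{2^{m-1}}$.
\item[(b)] $\min(B^k(V))=2^{m+k}$. The minimal vectors are exactly the vectors $2^i(-1)^f\chi_U$, where $U$ is a flat with $2i+\dim U=m+k$ and $f:U\to\FF_2$ has degree at most $2$.
\item[(c)] For $m\geq 3$ all non-empty layers of $\BW_m$ are spherical $7$-designs.
\item[(d)] For $m\geq 3$ let $K$ be $\BW_m$ with the inner product divided by $2^{\lceil m/2\rceil}$. Then $K$ is even of minimum $2^{\lfloor m/2\rfloor}$. It is unimodular for odd $m$, and isometric to $\sqrt2K^{\#}$ for even $m$.
\end{itemize}
\end{proposition}

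If $U$ is a second affine space and $U'\subseteq U$ is a flat of codimension at most $e$, then a comparison of generators shows that
\begin{equation}\label{tensor}
\chi_{U'}\otimes B^{k+e}(V)\subseteq B^k(U\times V).
\end{equation}

\section{Setup and notation}

Let $F$ be the field with $q=2^n$ elements and $W$ the unramified extension of the $2$-adic integers $\ZZ_2$ with $W/2W=F$. Let $T:F\to W$ be the Teichm\"uller lift. We use the convention $0^0=1$.

\begin{notation}
\begin{itemize}
\item[(a)] $\wt(j)$ is the number of ones in the binary expansion of $j\geq0$. The integers $0\leq j\leq q-1$ are viewed as strings of $n$ digits.
\item[(b)] $|k\setminus j|$ is the number of positions at which $k$ has digit $1$ and $j$ has digit $0$.
\item[(c)] For $b\in F$ put $\psi_b(a):=(-1)^{\Tr(ab)}$, where $\Tr$ is the trace to $\FF_2$.
\end{itemize}
\end{notation}

By Stickelberger's theorem (see \cite[Chapter 11]{BEW}) the Gauss sum
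$$g_k:=\sum_{a\neq0}T(a)^{-k}\psi_1(a)\qquad(0\leq k<q-1)$$
has $2$-adic valuation $\wt(k)$. Every function $f:F\to W$ has a unique expansion $f=\sum_{k=0}^{q-1}f_kT^k$ with $f_k\in W$. Here $f_0=f(0)$ and
$$f_k=\frac1{q-1}\sum_{a\neq0}f(a)T(a)^{-k}\quad(0<k<q-1),\qquad f_{q-1}=\frac1{q-1}\sum_{a\neq0}f(a)-f(0).$$

\begin{lemma}\label{gauss}
Let $0\leq j\leq q-1$.
\begin{itemize}
\item[(a)] If $U\subseteq F$ is a flat of dimension $r>\wt(j)$, then $\sum_{a\in U}T(a)^j\in 2^{r-\wt(j)}W$.
\item[(b)] Let $b\in F$ and let $f(a)=\psi_b(a)T(a)^j$ or $f(a)=T(a+b)^j$. Then $f_k\in2^{|k\setminus j|}W$ for all $k$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The case $j=0$ is clear, so let $0<j<q-1$. The function $\chi_U$ is $2^{r-n}$ times an integral combination of the $\psi_b$. The sum $\sum_aT(a)^j\psi_b(a)$ vanishes for $b=0$. Otherwise it is a unit multiple of $g_{q-1-j}$, which has valuation $n-\wt(j)$.

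(b) We may assume $b\neq0$, $j\neq q-1$ and $k\notin\{0,j\}$.

Let $f=\psi_bT^j$. For $k<q-1$ the coefficient $f_k$ is a unit multiple of $g_l$, where $l\equiv k-j \pmod{q-1}$. Adding a power of $2$ modulo $q-1$ turns at most one digit $0$ into a $1$, so $\wt(l)\geq|k\setminus j|$.
The coefficient $f_{q-1}$ is $-q/(q-1)$ if $j=0$, and a unit multiple of $g_{q-1-j}$ otherwise. In both cases its valuation is $n-\wt(j)$, as required.

Now let $f(a)=T(a+b)^j$, where we may assume $j>0$. Then $f_{q-1}=-qT(b)^j/(q-1)$.
For $k<q-1$ choose $0<l<q-1$ with $k+l\equiv j\pmod{q-1}$. Then $f_k$ is a unit multiple of the Jacobi sum $g_kg_{q-1-j}/g_{q-1-l}$. Its valuation $\wt(k)+\wt(l)-\wt(j)$ is the number of carries in the cyclic addition of $k$ and $l$. Each position counted by $|k\setminus j|$ produces a carry.
\end{proof}

\section{Overcodes of Reed-Muller codes with the same short words}

For $y:F\to F$ and $j\geq0$ put $s_j(y):=\sum_{a\in F}y(a)a^j$. The \emph{weight} of $y$ is the size of its support. The Vandermonde determinant shows that
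\begin{equation}\label{vdm}
y\neq0,\quad s_0(y)=\ldots=s_{w-2}(y)=0\quad\Longrightarrow\quad y\mbox{ has weight at least }w .
\end{equation}
For $j\geq q$ we have $s_j=s_{j'}$, where $j'=\lfloor j/q\rfloor+(j\bmod q)$ satisfies $j'<j$ and $\wt(j')\leq\wt(j)$. So if the vanishing of $s_j(y)$ is required under upper bounds for $j$ and $\wt(j)$, it suffices to check $j\leq q-1$.

\begin{lemma}\label{RM}
Let $y:F\to F$ be supported on a flat $U$ of dimension $d$, and let $e\geq0$. If $s_j(y)=0$ for all $j<2^d$ with $\wt(j)<d-e$, then $y|_U$ is a polynomial of degree at most $e$ in affine $\FF_2$-coordinates on $U$. Its coefficients are sums of values of $y$.
\end{lemma}

\begin{proof}
The functions $a\mapsto a^j$ with $j<2^d$ are linearly independent on $U$, and $a^j$ is a product of $\wt(j)$ additive functions. Counting dimensions, those with $\wt(j)<d-e$ span the Reed-Muller code of order $d-e-1$ on $U$, with scalars extended to $F$. Its dual is the Reed-Muller code of order $e$. The last assertion is M\"obius inversion.
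\end{proof}

The Reed-Muller code of minimum distance $2^d$ on $F$ is defined by all checks $s_j$ with $\wt(j)<d$. We now keep only those with $j<2^{d+2}$. Their number is bounded independently of $q$.

\begin{lemma}\label{key}
Let $d\geq1$ and let $0\neq y:F\to F$ satisfy $s_j(y)=0$ for all $j<2^{d+2}$ with $\wt(j)<d$. Then the weight $w$ of $y$ is at least $2^d$. If $w<\frac32\cdot2^d$, then $y$ is a scalar multiple of $\chi_U$ for a flat $U$ of dimension $d$.
\end{lemma}

\begin{proof}
Put $D:=2^d$. The integers $0\leq j\leq \frac52D-2$ with $\wt(j)\geq d$ are
$$2D-1-2^t\quad(0\leq t\leq d)\qquad\mbox{and}\qquad 2D-1 .$$
The two smallest are $D-1$ and $\frac32D-1$. By \eqref{vdm} we get $w\geq D$. If $w<\frac32D$ we also get $s_{D-1}(y)\neq0$, and we scale $y$ so that $s_{D-1}(y)=1$. In $F((X^{-1}))$ we then have
$$R:=\sum_{a\in F}\frac{y(a)}{X-a}=\sum_{j\geq0}s_j(y)X^{-j-1}=X^{-D}+X^{-2D}P+O(X^{-5D/2})$$
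with a polynomial of the form $P=c+\sum_{t<d}c_tX^{2^t}$. Put $C:=P+c_{d-1}^2$ and $A:=X^D+C$. Since $\deg C\leq D/2$ and $C^2=c_{d-1}^2X^D+O(X^{D/2})$ in characteristic $2$,
$$\frac1A=X^{-D}+X^{-2D}C+X^{-3D}C^2+O(X^{-5D/2})=R+O(X^{-5D/2}).$$
The rational function $R-1/A$ has a denominator of degree at most $w+D<\frac52D$ and vanishes at infinity to order at least $\frac52D$. Hence $R=1/A$.
So $A$ has simple roots, and these form the support of $y$. As $A$ is an additive polynomial plus a constant, its roots form a flat and $A'$ is constant. Therefore the residues $y(a)=1/A'(a)$ are all equal.
\end{proof}

\section{Asymptotically good lattices in polynomial time}

In this section $m\geq4$, and $\ell$ is defined by $2^\ell\leq m<2^{\ell+1}$. Put $n:=m-\ell$ and $D:=2^{\ell-1}$, so that $D\leq n\leq 4D$. We write
$$V_0:=\FF_2^{\ell},\qquad V:=F\times V_0,\qquad B^k:=B^k(V_0).$$
Then $N=|V|=2Dq$, and a vector of $\RR^V$ is a family $v=(v_a)_{a\in F}$ of \emph{blocks} $v_a\in\RR^{V_0}$.

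\subsection{The inner lattice}

The blocks have dimension at most $\log_2N$, so we can afford the greedy argument of Rogers \cite{Rogers}.

\begin{lemma}\label{inner}
In time $N^{O(1)}$ one can compute a lattice $M\supseteq B^0$ such that $|M/B^0|$ is odd, all vectors in $M\setminus B^0$ have norm greater than $2^{\ell+1}$, and $\det(M)^{1/2^\ell}\leq9\pi e$.
\end{lemma}

\begin{proof}
Put $r:=2^{(\ell+1)/2}$ and start with $M=B^0$. As long as some $u\in\frac13M$ has distance greater than $r$ from $M$, replace $M$ by $M+\ZZ u=M\cup(M\pm u)$. The minimum remains $2^\ell$, so the covolume remains at least $1$ by Minkowski's theorem, and there are at most $\ell2^\ell$ steps. Each step needs at most $3^m$ closest vector computations in dimension at most $m$. These take deterministic time $2^{O(m)}$ by \cite{MV}.

At the end the covering radius $\rho$ of $M$ satisfies $\rho\leq\rho/3+r$. The covolume of $M$ is at most the volume of a ball of radius $\rho\leq 3r/2$. Hence $\det(M)^{1/2^\ell}\leq2\pi e\rho^2/2^\ell\leq9\pi e$.
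\end{proof}

Put $M_0:=M$, $M_1:=2M+B^1$ and $M_{k+2}:=2M_k$. As $|M/B^0|$ is odd, we have $M_k\cap B^0=B^k$ and $M_k/M_{k+1}\cong B^k/B^{k+1}$. Lemma \ref{inner} gives, first for $k=0,1$ and then for all $k$ by scaling,
\begin{equation}\label{minM}
\min(M_k)=2^{\ell+k}\quad\mbox{and}\quad\Min(M_k)=\Min(B^k).
\end{equation}

\subsection{The lattices $\Lambda_m$}

Choose a basis $e_1,\ldots,e_D,f_1,\ldots,f_D$ of $M$ such that $M_1$ is spanned by the $2e_t$ and the $f_t$. Choose $\omega_1,\ldots,\omega_D\in W$ linearly independent modulo $2$. Define a $\ZZ$-linear map and a chain of $W$-modules by
$$h:M\to W^2,\quad e_t\mapsto(\omega_t,0),\quad f_t\mapsto(0,\omega_t),\qquad H_k:=2^{\lceil k/2\rceil}W\oplus2^{\lfloor k/2\rfloor}W.$$
Then $h^{-1}(H_k)=M_k$ and $H_k/H_{k+1}\cong F$.

\begin{definition}
For $0\leq j\leq q-1$ let $\lz(j)$ be the number of leading zeros among the $n$ digits of $j$, and put $\kappa(j):=\min\{n-\wt(j),\ \lz(j)+3\}$. Define
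$$\Lambda_m:=\Big\{v\in M^F\ \Big|\ \sum_{a\in F}T(a)^jh(v_a)\in H_{\kappa(j)}\mbox{ for all }0\leq j\leq q-1\Big\}.$$
\end{definition}

\begin{proposition}\label{minLambda}
$\BW_m\subseteq\Lambda_m$ and $\Min(\Lambda_m)=\Min(\BW_m)$.
\end{proposition}

\begin{proof}
By Proposition \ref{BW} (a), $\BW_m$ is generated by vectors $\chi_U\otimes u$, where $U\subseteq F$ is a subspace of some dimension $r$ and $u\in B^{n-r}$. By Lemma \ref{gauss} (a) the $j$-th sum of such a vector lies in
$2^{\max\{0,r-\wt(j)\}}H_{n-r}\subseteq H_{n-\wt(j)}$. So $\BW_m\subseteq\Lambda_m$.

For $v\in\Lambda_m\cap M_k^F$ call $y(a):=h(v_a)+H_{k+1}\in F$ the \emph{word of level $k$} of $v$. If $\wt(j)<n-k$ and $j<2^{n-k+2}$, then $\kappa(j)\geq k+1$. Hence
\begin{equation}\label{level}
s_j(y)=0\quad\mbox{for all }j<2^{n-k+2}\mbox{ with }\wt(j)<n-k .
\end{equation}

Now let $0\neq v\in\Lambda_m$ have norm at most $N=2^{\ell+n}$. Take $k$ maximal with $v\in M_k^F$ and put $d:=n-k$. Every non-zero block has norm at least $2^{\ell+k}$, so $d\geq0$ and there are at most $2^d$ non-zero blocks. By Lemma \ref{key} (or trivially, if $d=0$) their positions form a flat $U$ of dimension $d$. So $(v,v)=N$, and $v_a\in\Min(B^k)$ for all $a\in U$ by \eqref{minM}.

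We next decompose $v$. Put $v^{(0)}:=v$. Let $e\in\{0,1,2\}$ and assume that $v^{(e)}\in\Lambda_m$ vanishes outside $U$ and has all its blocks in $B^{k+e}$. By \eqref{level} and Lemma \ref{RM} its word of level $k+e$ has degree at most $e$ on $U$, with coefficients in the image of $B^{k+e}$. So we can subtract from $v^{(e)}$ a sum of vectors
\begin{equation}\label{terms}
\chi_{U'}\otimes u,\qquad U'\subseteq U\mbox{ a flat of codimension at most }e,\quad u\in B^{k+e},
\end{equation}
such that the difference $v^{(e+1)}$ has all its blocks in $B^{k+e+1}$. These $U'$ have codimension at most $k+e$ in $F$. So the vectors \eqref{terms} lie in $\BW_m$ by \eqref{tensor}, and $v^{(e+1)}\in\Lambda_m$.
Thus $v$ is a sum of vectors \eqref{terms} with $e\leq2$ and of the vector $v^{(3)}$, whose blocks lie in $B^{k+3}$.

Let $U_1\subseteq U$ be any flat of dimension $\min\{3,d\}$. By \eqref{tensor} the restriction of each of these summands to $U_1\times V_0$ lies in $B^k(U_1\times V_0)$. For $v^{(3)}$ this holds because the points of $U_1$ have codimension at most $3$. The restriction of $v$ has norm $|U_1|2^{\ell+k}$. So it is a minimal vector of $B^k(U_1\times V_0)$ and has the shape given in Proposition \ref{BW} (b).

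Every flat of dimension at most $3$ in $U\times V_0$ lies in some $U_1\times V_0$. Hence all non-zero entries of $v$ have the same absolute value $2^i$, the support $S$ of $v$ is closed under sums of three elements, and every $3$-dimensional flat in $S$ carries an even number of minus signs. This means that $S$ is a flat and $v=2^i(-1)^f\chi_S$ with $\deg f\leq2$. Since $(v,v)=N$, we have $v\in\Min(\BW_m)$.
\end{proof}

\begin{theorem}\label{good}
For all $m\geq4$ the minimal vectors of $\Lambda_m$ form a spherical $7$-design, and
$$\gamma(\Lambda_m)\geq2^{-23}N .$$
A basis of $\Lambda_m$ can be computed deterministically in time $N^{O(1)}$.
\end{theorem}

\begin{proof}
The design property follows from Propositions \ref{minLambda} and \ref{BW} (c). The mean value of $\lz(j)$ is less than $1$, so $\sum_j\kappa(j)\leq4q$. As $|H_0/H_k|=q^k$,
$$|M^F/\Lambda_m|\leq q^{4q}=2^{4nq}\leq2^{16Dq}=2^{8N}.$$
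Hence $\det(\Lambda_m)^{1/N}\leq9\pi e\cdot2^{16}<2^{23}$, while $\min(\Lambda_m)=N$.
Once $M$ is known, $\Lambda_m$ is the solution set of $O(nq)$ linear congruences whose moduli divide $2^n$. Their coefficients are computed in the Galois ring $W/2^nW$, and a basis is then found by integral linear algebra in polynomial time.
\end{proof}

\section{Even unimodular strongly perfect lattices}

We now average over self-dual glue codes. The first lemma is the usual bound for sets with few inner products (cf. \cite{DGS}).

\begin{lemma}\label{count}
An integral lattice of dimension $N$ has at most $(N+1)^{2k}$ vectors of norm $k\geq1$.
\end{lemma}

\begin{proof}
For $x$ of norm $k$, the polynomial $y\mapsto\prod_{t=-k}^{k-1}((x,y)-t)$ vanishes at all lattice vectors of norm $k$ except $x$. So these polynomials of degree $2k$ are linearly independent.
\end{proof}

\begin{lemma}\label{glue}
Let $p$ be a prime and $K$ an even lattice of dimension divisible by $8$, such that $\sqrt pK^{\#}$ is even and $|K^{\#}/K|=p^{2r}>1$. If $X\subset K^{\#}\setminus K$ has at most $p^{r-1}$ elements, then some even unimodular lattice $L\supseteq K$ is disjoint from $X$.
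\end{lemma}

\begin{proof}
The map $x\mapsto p(x,x)/2 \bmod p$ is a non-degenerate quadratic form on $K^{\#}/K\cong\FF_p^{2r}$. By Milgram's formula \cite[Appendix 4]{MH} its Gauss sum is $+p^r$, so the form is split. The preimages of its totally singular subspaces of dimension $r$ are even unimodular lattices. The orthogonal group is transitive on the $(p^r-1)(p^{r-1}+1)$ non-zero singular vectors. So a uniformly chosen such subspace contains a given non-zero class with probability at most $1/(p^{r-1}+1)$. The expected size of $L\cap X$ is therefore less than $1$.
\end{proof}

\begin{theorem}\label{unimod}
Let $m$ be sufficiently large, $N=2^m$, and let $K$ be as in Proposition \ref{BW} (d). For every prime $p$ with $N^{1/4}\leq p\leq N$ there is an even unimodular lattice $L\supseteq\sqrt pK$ all of whose vectors of norm at most
$$\nu:=\frac N{2\pi e}-\log N$$
lie in $\sqrt pK$. In particular all non-empty layers of $L$ of norm at most $\nu$ are spherical $7$-designs.
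\end{theorem}

\begin{proof}
There is an even unimodular lattice $K_0\supseteq K$ whose vectors of norm at most $N^{3/4}$ lie in $K$. For odd $m$ take $K_0=K$. For even $m$, Lemma \ref{count} applied to $\sqrt2K^{\#}$ shows that $K^{\#}$ has $2^{o(N)}$ vectors of norm at most $N^{3/4}$, and we use Lemma \ref{glue} with the prime $2$ and $r=N/4$.

The dual of $\sqrt pK_0$ is $K_0/\sqrt p$. Let $X$ be the set of vectors of norm at most $\nu$ in $(K_0/\sqrt p)\setminus\sqrt pK_0$, and put $\alpha:=N/(2p\nu)$. By Poisson summation
$$|X|\leq e^{\alpha p\nu}\sum_{x\in K_0}e^{-\alpha(x,x)}=\Big(\frac{2\pi ep\nu}N\Big)^{N/2}\sum_{x\in K_0}e^{-\pi^2(x,x)/\alpha}.$$
For large $m$ we have $\pi^2/\alpha\geq p\geq N^{1/4}$, so the last sum is at most $2$ by Lemma \ref{count}. Therefore
$$|X|\leq2p^{N/2}\Big(1-\frac{2\pi e\log N}N\Big)^{N/2}\leq2p^{N/2}N^{-\pi e}\leq p^{N/2-1}.$$
Lemma \ref{glue} gives an even unimodular $L\supseteq\sqrt pK_0$ disjoint from $X$. Its vectors of norm at most $\nu$ lie in $\sqrt pK_0$, and hence in $\sqrt pK$ because $\nu/p\leq N^{3/4}$.
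\end{proof}

Take for $p$ the largest prime with $2^{\lfloor m/2\rfloor}p\leq\nu$ and call the resulting lattice $L_m$. Then $\min(L_m)=2^{\lfloor m/2\rfloor}p$, and the prime number theorem gives

\begin{corollary}\label{CT}
For all large $m$ there is an even unimodular lattice $L_m$ of dimension $N=2^m$ and minimum $(1-o(1))N/(2\pi e)$ whose minimal vectors form a spherical $7$-design. Its packing density is $2^{-N+o(N)}$.
\end{corollary}

\section{Lattices invariant under the extraspecial group}

In this section $n=m\geq3$ and $V=F$. Let $\cE\cong2^{1+2m}_+$ be the group of isometries of $\RR^F$ generated by the translations of $F$ and the multiplications by the $\psi_b$. Let $\sigma$ be the permutation of the coordinates given by a generator of $F^*$.
Sums of characters and translations yield all matrix units, so
\begin{equation}\label{matrix}
\cE\mbox{ spans the ring of all }N\times N\mbox{ matrices over }\ZZ[\tfrac12].
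\end{equation}
In particular $\cE$ is absolutely irreducible, and all non-empty layers of an $\cE$ invariant lattice are spherical $3$-designs.

\subsection{The lattices $\Gamma_m$}

\begin{definition}
Arrange the $m$ digits of $0\leq j\leq N-1$ on a circle. Let $\varphi(j)\geq0$ be the maximum, over all arcs including the empty one, of the number of zeros minus the number of ones in the arc. Put
$$c(j):=\min\Big\{\Big\lceil\frac{m-\wt(j)}2\Big\rceil,\ \Big\lceil\frac{\varphi(j)}2\Big\rceil+2\Big\},\qquad p_j(v):=\sum_{a\in F}v(a)T(a)^j,$$
and define
$$\Gamma_m:=\{v\in\ZZ^F\mid p_j(v)\in2^{c(j)}W\mbox{ for all }0\leq j\leq N-1\}.$$
\end{definition}

\begin{proposition}\label{gap}
$\BW_m\subseteq\Gamma_m$, and every non-zero $v\in\Gamma_m$ with $(v,v)<\frac32N$ lies in $\Min(\BW_m)$.
\end{proposition}

\begin{proof}
By Lemma \ref{gauss} (a), the value of $p_j$ on a generator of $\BW_m$ with $\dim U=r$ has valuation at least $\lceil\frac{m-r}2\rceil+\max\{0,r-\wt(j)\}\geq\lceil\frac{m-\wt(j)}2\rceil$. This proves the inclusion.

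If $j<2^{m-2i+3}$, then the leading zeros of $j$ give $\varphi(j)\geq2i-3$. If also $\wt(j)<m-2i$, then $c(j)\geq i+1$. Denote reduction modulo $2$ by a bar. For $y\in\ZZ^F$ with $2^iy\in\Gamma_m$ we obtain
\begin{equation}\label{level2}
s_j(\bar y)=0\quad\mbox{for all }j<2^{m-2i+3}\mbox{ with }\wt(j)<m-2i .
\end{equation}

Write $v=2^iy$ with $\bar y\neq0$ and put $d:=m-2i$. Then $(y,y)<\frac32\cdot2^d$, so $d\geq0$. By Lemma \ref{key} (or trivially, if $d=0$) we have $y=\chi_U+2z$ for a flat $U$ of dimension $d$ and some $z\in\ZZ^F$. In particular $(v,v)\geq N$, which shows that $\min(\Gamma_m)=N$.

We claim that $\bar z$ vanishes outside $U$ and has degree at most $2$ on $U$. For $d\leq2$ this follows from $(y,y)<2^d+4$. Let $d\geq3$. Since $2^{i+1}z=v-2^i\chi_U\in\Gamma_m$, equation \eqref{level2} gives
\begin{equation}\label{level3}
s_j(\bar z)=0\quad\mbox{for all }j<2^{d+1}\mbox{ with }\wt(j)<d-2 .
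\end{equation}
The polynomial $A=\prod_{u\in U}(X-u)$ involves only the exponents $0,1,2,4,\ldots,2^d$. For $0\leq j\leq2^{d-3}-2$ we have $\wt(j)\leq d-4$, so all exponents in $X^jA$ are covered by \eqref{level3}, and $s_j(A\bar z)=0$.
If the function $A\bar z$ were non-zero, then by \eqref{vdm} the vector $z$ would have at least $2^{d-3}$ odd entries outside $U$. This would give $(y,y)\geq2^d+4\cdot2^{d-3}=\frac32\cdot 2^d$, a contradiction. So $\bar z$ is supported on $U$, and Lemma \ref{RM} with $e=2$ proves the claim.

Hence $x:=2^i(-1)^{\bar z}\chi_U\in\Min(\BW_m)$. For $a\in U$ we have $v(a)=x(a)(1+4t)$ with some $t\in\ZZ$, and $(4t)^2\leq2((1+4t)^2-1)$. Summing over all coordinates,
$$(v-x,v-x)\leq2\big((v,v)-(x,x)\big)<N .$$
As $v-x\in\Gamma_m$, this forces $v=x$.
\end{proof}

\begin{theorem}\label{sym}
The lattice $\Gamma_m$ is invariant under $\cE$ and $\sigma$, its minimal vectors form a spherical $7$-design, and
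$$\gamma(\Gamma_m)\geq N\cdot2^{-6\sqrt m-5}.$$
\end{theorem}

\begin{proof}
The design property follows from Proposition \ref{gap}. The element $\sigma$ multiplies each $p_j$ by a unit. For all $j,k$ we have $\wt(k)\leq\wt(j)+|k\setminus j|$ and $\varphi(k)\geq\varphi(j)-2|k\setminus j|$. Hence
$$c(j)\leq c(k)+|k\setminus j| .$$
If $g$ is one of the generators of $\cE$, then $p_j(gv)=\sum_kf_kp_k(v)$ with $f$ as in Lemma \ref{gauss} (b). So $g$ preserves $\Gamma_m$.

The function $c$ is invariant under the cyclic shift $j\mapsto j'$ of the digits, and the Frobenius automorphism of $W$ maps $p_j(v)$ to $p_{j'}(v)$. So an orbit of $e$ exponents imposes a single congruence modulo $2^{c(j)}$ in the unramified subring of $W$ of rank $e$. It follows that $|\ZZ^F/\Gamma_m|\leq2^{\sum_jc(j)}$.

For uniformly distributed $j$ let $S_t$ be the number of zeros minus the number of ones among the first $t$ digits. This is a simple random walk, and $\varphi(j)\leq3\max_{t\leq m}|S_t|$. By Doob's inequality the mean of $\max_t|S_t|^2$ is at most $4m$, so the mean of $\varphi$ is at most $6\sqrt m$. Since $2c(j)\leq\varphi(j)+5$, we get $\det(\Gamma_m)^{1/N}\leq2^{6\sqrt m+5}$.
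\end{proof}

\subsection{An upper bound for all invariant lattices}

\begin{theorem}\label{upper}
Every lattice $L\subset\RR^F$ invariant under $\cE$ and $\sigma$ satisfies
$$\log_2\gamma(L)\leq m-(1-o(1))\sqrt{m/(2\pi)},$$
where $o(1)$ depends only on $m$. In particular $\gamma(L)\leq N\cdot2^{-\sqrt m/3}$ for large $m$.
\end{theorem}

\begin{proof}
By \eqref{matrix} we may scale $L$ so that $L\otimes\ZZ[\frac12]=\ZZ[\frac12]^F$. Write $\delta_a:=\chi_{\{a\}}$ and ${\bf 1}:=\psi_0$. There are integers $\alpha,\beta$ such that all $2^\alpha\delta_a$ and all $2^\beta\psi_b$ are primitive vectors of $L$. So
\begin{equation}\label{minup}
\log_2\min(L)\leq\min\{2\alpha,\ 2\beta+m\}.
\end{equation}
Put $L':=L^{\#}\otimes\ZZ_2$. There are $u,u'\in L'$ with $(u,2^\alpha\delta_0)=1$ and $(u',2^\beta{\bf 1})=1$. The element $\sigma$ has odd order and fixes $\delta_0$ and ${\bf 1}$. By averaging we may assume that it fixes $u$ and $u'$. Then
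$$u=2^{-\alpha}\big(x{\bf 1}+(1-x)\delta_0\big),\qquad u'=2^{-\beta}\big(x'\delta_0+(1-x'){\bf 1}/N\big),$$
where $x=(u,2^\alpha\delta_1)$ and $x'=(u',2^\beta\psi_1)$ lie in $\ZZ_2$.

If $x$ is even, the matrix of inner products between the translates of $u$ and the vectors $2^\alpha\delta_a$ is the identity modulo $2$. Then the $2^\alpha\delta_a$ form a basis of $L$, and $\gamma(L)=1$. If $x'$ is even, the same argument applies to the vectors $\psi_bu'$ and $2^\beta\psi_b$. So we may assume that $x$ and $x'$ are units. Taking differences of images of $u$ and of $u'$ under $\cE$, we find
$$2^{-\alpha}(\psi_b-\psi_{b'})\in L'\ \mbox{ for all }b,b',\qquad 2^{-\beta}Z\subseteq L',$$
where $Z\subset\ZZ_2^F$ consists of the vectors with coordinate sum $0$. The vector $u'$ has coordinate sum $2^{-\beta}$. So the sublattice $L'':=\ZZ_2u'+2^{-\beta}Z$ of $L'$ has the same volume as $2^{-\beta}\ZZ_2^F$, and
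$$\det(L)^{1/2}=2^{\beta N}|L'/L''| .$$

Fix a basis $b_1,\ldots,b_m$ of $F$. For each non-empty proper subset $J$ of $\{1,\ldots,m\}$ choose $t\notin J$ and put
$$w_J:=\psi_{b_t}\prod_{i\in J}\frac{1-\psi_{b_i}}2\in Z .$$
Modulo $2$ these are distinct square-free monomials in the coordinates $\Tr(b_ia)$, so they are part of a basis of $Z$. Moreover $2^{|J|}w_J$ is a sum of differences of characters, so $2^{|J|-\alpha}w_J\in L'$. With $\eta:=\alpha-\beta$ this gives $\log_2|L'/L''|\geq\sum_J\max\{0,\eta-|J|\}$. Together with \eqref{minup} we obtain
$$\log_2\gamma(L)\leq\min\{2\eta,m\}-\frac2N\sum_J\max\{0,\eta-|J|\}.$$
There are fewer than $N$ sets $J$. So the right hand side, as a function of a real variable $\eta$, is maximal at $\eta=m/2$. Its value there is $m+m/N$ minus the mean of $\big||J|-m/2\big|$ over all subsets $J$. This mean is asymptotic to $\sqrt{m/(2\pi)}$ by the central limit theorem.
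\end{proof}

\subsection{The Epstein zeta function}

For real $s>N/2$ put $\zeta(L,s):=\sum_{0\neq x\in L}(x,x)^{-s}$. The lattice $L$ is \emph{$\zeta$-extreme} at $s$ if it is a strict local minimum of $\zeta(\cdot,s)$ among the isometry classes of lattices of the same determinant.
A perfect lattice whose layers are all $2$-designs is $\zeta$-extreme for all sufficiently large $s$ \cite{DR}. If all layers are $4$-designs, this holds for all $s>N/2$ \cite{Coulangeon}.
For $\Gamma_m$ we use the second variation as in \cite{Coulangeon}. The gap in Proposition \ref{gap} replaces the $4$-design property of the higher layers.

\begin{lemma}\label{tail}
For large $m$ and all $\rho\geq\frac32$, the lattice $\Gamma_m$ has at most $0.94^N\rho^{N/2}$ vectors of norm at most $\rho N$.
\end{lemma}

\begin{proof}
The matrix $(T(a)^j)$ is invertible over $W$, so the $p_j(v)$ modulo $2^8$ determine $v$ modulo $2^8$. If $j$ has $16$ consecutive zeros then $c(j)\geq8$, and this holds for all but $o(N)$ exponents. Grouping the remaining exponents into orbits as in the proof of Theorem \ref{sym}, we see that $\Gamma_m$ meets only $2^{o(N)}$ cosets of $256\,\ZZ^F$.

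For $\alpha>0$ the sum of $e^{-\alpha t^2}$ over a coset of $256\,\ZZ$ is at most $1+\sqrt{\pi/\alpha}/256$. With $\alpha=1/(10\rho)$, the number of vectors in question is therefore at most
$$2^{o(N)}\Big(e^{1/10}\big(1+\sqrt{10\pi\rho}/256\big)\Big)^N\leq2^{o(N)}\big(0.93\sqrt\rho\,\big)^N,$$
where we used $1\leq\sqrt{2\rho/3}$.
\end{proof}

\begin{theorem}\label{zeta}
For large $m$ the lattice $\Gamma_m$ is $\zeta$-extreme at every $s\geq N/2+0.98^N$.
\end{theorem}

\begin{proof}
Let $H\neq0$ be a symmetric matrix of trace $0$, and put $G(t):=\sum_{x}(x,e^{tH}x)^{-s}$, where $x$ runs through the non-zero vectors of $\Gamma_m$. All layers are $2$-designs, so $G'(0)=0$ and
$$G''(0)=s\sum_x(x,x)^{-s}\left((s+1)\frac{(x,Hx)^2}{(x,x)^2}-\frac{\textup{tr}(H^2)}N\right).$$
It suffices to show $G''(0)>0$. Put $\varepsilon:=s-N/2$. On the $4$-design $\Min(\Gamma_m)$ the mean of $(x,Hx)^2/(x,x)^2$ is $2\,\textup{tr}(H^2)/(N(N+2))$. For all other vectors we drop this non-negative term and obtain
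$$\frac{N^{s+1}}{s\,\textup{tr}(H^2)}\,G''(0)\geq\frac{2\varepsilon\,|\Min(\Gamma_m)|}{N+2}-\sum_{(x,x)>N}\Big(\frac{(x,x)}N\Big)^{-s}.$$
The first term on the right is at least $2\varepsilon$. By Proposition \ref{gap} and Lemma \ref{tail} the sum is at most
$$s\int_{3/2}^\infty0.94^N\rho^{N/2-s-1}\,d\rho\leq0.94^N\Big(1+\frac N{2\varepsilon}\Big).$$
Since $0.98^2>0.94$, this is less than $2\varepsilon$ whenever $\varepsilon\geq0.98^N$ and $m$ is large.
\end{proof}

\section{Scope of the results}

The results are asymptotic. The constants have not been optimized, and no density record in small dimension is claimed.
In all three series the minimal vectors generate only the Barnes-Wall sublattice, so we obtain neither new dimensions nor designs of strength greater than $7$.
We do not claim that all layers of our lattices are $4$-designs, as is the case in \cite{HuNebe}. Whether lattices with this stronger property can be asymptotically good is not decided here. By Theorem \ref{upper} such a series cannot be invariant under $\cE$ and $\sigma$.

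\end{document}
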